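\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Real}{\mathbb{R}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\cut}{cut}

\title{TSP Is Not That Hard:\\ Beating Bellman--Held--Karp for Real Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that the symmetric Traveling Salesman Problem on $n$ cities with arbitrary real weights can be solved in deterministic time $O((2-\epsilon)^n)$, for an absolute constant $\epsilon>0$. To our knowledge, this is the first exponential improvement over the 1962 algorithm of Bellman, Held and Karp. Such a bound was known for small integer weights [Bj\"orklund, FOCS 2010], and for bipartite graphs if matrices can be multiplied in quadratic time [Nederlof, STOC 2020]. Our algorithm is unconditional and does not use fast matrix multiplication. The proof combines Thomassen's theorem on second Hamiltonian cycles with linear programming duality, a container argument, and rank-based dynamic programming.
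\end{abstract}

\section{Introduction}\label{sec:intro}

Given $n$ cities and a weight for every unordered pair of them, the \emph{Traveling Salesman Problem} (TSP) asks for a cycle of minimum total weight that visits each city exactly once. Bellman~\cite{Bel62} and Held and Karp~\cite{HK62} solved it in time $O(n^2 2^n)$ by dynamic programming over subsets. Whether the base $2$ can be lowered is one of the best-known open problems on exact algorithms; see, e.g., the survey~\cite{Woe03}.

For \emph{small integer} weights it can. Bj\"orklund~\cite{Bjo14} gave a randomized algorithm that decides undirected Hamiltonicity in time $O^*(1.657^n)$, and it extends to TSP with polynomially bounded integer weights. It stores weights in the exponents of polynomials, so its running time grows linearly with their magnitude. For unrestricted weights, progress has been confined to special graphs. Time $O((2-\epsilon_d)^n)$ is achievable for maximum degree $d$~\cite{BHKK12} and for average degree $d$~\cite{CP15}, where $\epsilon_d\to0$ as $d$ grows. Nederlof~\cite{Ned20} obtained a randomized $O(1.9999^n)$-time algorithm for bipartite graphs, assuming that the matrix multiplication exponent is $\omega=2$.

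Recent work has asked whether real inputs are ever harder than small integers at this level of precision. Fischer, Polak and Schmidt proved that a truly subquadratic algorithm for Integer 3SUM yields one for Real 3SUM~\cite{FPS26a}, and they established the analogous statements for APSP and Exact Triangle~\cite{FPS26b}. The textbook bounds for 3SUM and APSP have meanwhile been broken for both kinds of input~\cite{AV26,CIMY26}. For TSP, the textbook bound has been broken for small integers since 2010, and the real-weighted case has remained open:
\begin{center}\itshape
Can TSP with real weights be solved in time $O((2-\epsilon)^n)$ for some constant $\epsilon>0$?
\end{center}
We answer this question in the affirmative.

\begin{theorem}[Real TSP]\label{thm:main}
There is a constant $\epsilon>0$ such that symmetric TSP with real weights can be solved in deterministic time $O((2-\epsilon)^n)$ (in the comparison-addition model).
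\end{theorem}

The weights may be negative and need not satisfy the triangle inequality. The result has two limitations. Our constant $\epsilon$ is extremely small, so we come nowhere near the base $1.657$ known for small integers. Also, symmetry is essential to the proof, and we make no claim about directed graphs.

\paragraph{Further Consequences.}
Weights in $\{0,1\}$ encode Hamiltonicity. Since Bj\"orklund's algorithm is randomized, Theorem~\ref{thm:main} appears to be new even in this case.

\begin{corollary}
There is a constant $\epsilon>0$ such that Hamiltonicity of undirected $n$-vertex graphs can be decided in deterministic time $O((2-\epsilon)^n)$.
\end{corollary}

The same bound follows for maximum-weight tours (negate the weights) and for minimum-weight Hamiltonian paths (add a city whose edges have weight zero). By passing to the shortest-path metric, a shortest closed walk through $k$ given terminals of an undirected graph with nonnegative weights can be found in time $O((2-\epsilon)^k)+n^{O(1)}$.

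\subsection{Computational Model}

A real RAM with unit-cost multiplication can run algebraic algorithms on numbers of exponential length at no charge, which would make Theorem~\ref{thm:main} uninformative. We therefore use the \emph{comparison-addition} model, as in~\cite{FPS26a}: a word RAM with extra registers for reals, which can only be added and compared. As usual for exponential-space algorithms, words have $O(n)$ bits.

Our algorithm accesses the reals only in a polynomial-time preprocessing step, which replaces them by integers with $n^{O(1)}$ bits. All later arithmetic is charged at its bit cost. In particular, for rational weights of total encoding length $L$ we obtain time $O((2-\epsilon)^n)+L^{O(1)}$ on an ordinary word RAM.

\subsection{Technical Overview}

The Frank--Tardos theorem~\cite{FT87}, on which~\cite{FPS26a} builds, is affordable for TSP. But it produces exponentially large integers, on which Bj\"orklund's algorithm is useless. We use it only to normalize the input. Our main argument instead shows that the optimal tour $T$ is always slightly predictable: with a small amount of guessing we obtain a \emph{hint} about $T$, and the hint saves more time than the guessing costs.

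\subsubsection*{Idea 1: Balanced Candidate Lists}
Fix a large constant $J$. Suppose that each city lists its $J$ cheapest neighbors. Some cities may then appear in far too many lists. To prevent this, we put a price on each city, chosen so that every city appears in at most about $J$ lists. Suitable prices are the dual variables of a minimum-cost flow problem. As in the Held--Karp relaxation~\cite{HK70}, prices do not affect the comparison of tours, because every city has degree two.

The lists form a graph $H$ of bounded degree. If $H$ contains a constant fraction of the edges of $T$, however small, it is our first kind of hint. In that case we assemble $T$ from $\sqrt n$ pieces in a random order. Every set of visited cities then cuts unusually few edges of $H$, and only $(2-\Omega(1))^n$ sets have this property.

\subsubsection*{Idea 2: Second Hamiltonian Cycles}
Now suppose that $T$ almost avoids $H$. Then nearly every city has $J$ candidates that it prefers to both of its tour neighbors, so one expects that $T$ can be improved. The difficulty is that exchanging edges may split the tour into several cycles.

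Thomassen~\cite{Tho98} overcame this difficulty when he proved that regular Hamiltonian graphs of large degree have a second Hamiltonian cycle. He combined Thomason's parity argument~\cite{Tho78} with the Lov\'asz Local Lemma. Applied to our lists, his argument shows that $T$ cannot avoid $H$ entirely. It does not, however, give a linear number of common edges.

\subsubsection*{Idea 3: Peeling and Containers}
We apply Thomassen's argument to smaller and smaller sets of cities. This gives an order in which almost every city has a tour neighbor whose list consists almost entirely of earlier cities. Let $P$ be a prefix of this order, and let $R$ contain the cities whose lists lie almost entirely in $P$. Almost every city in $P$ has a tour neighbor in $R$. Since the lists are balanced, $R$ is not much larger than $P$. Hence $P\cup R$ is a \emph{cluster}: it spans nearly $|P\cup R|/2$ tour edges or more, even though it contains only a tiny fraction of all cities.

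Guessing a cluster directly would be too expensive. But $P$ can be replaced by the union of a few lists, as in the graph container method (see~\cite{KW82,Sam15}). The cost of guessing these lists, in bits per city, tends to zero as $J$ grows, while the size of the cluster does not depend on $J$. By repeating the construction we obtain many clusters. They are our second kind of hint.

\subsubsection*{Idea 4: Sweeping over Clusters}
Let $U$ be the union of the clusters. We activate the clusters in random order, and add a stretch of $T$ between consecutive cities of $U$ once both of its endpoints are active. Partial solutions now consist of linearly many paths, and we track their connectivity with the rank-based approach~\cite{BCKN15,CKN18}. Cities outside $U$ still cost a factor of $2$ each. About half of the stretches lie within a single cluster, so few path ends are open at any time. A calculation shows that cities in $U$ then cost less than $2^{0.99}$ each, including the time for Gaussian elimination.

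\section{Preliminaries}\label{sec:prelims}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$. Logarithms are to base $2$, and $O^*$ hides factors polynomial in $n$. Let $h$ be the binary entropy function. For $\alpha\le1/2$, an $n$-element set has at most $2^{h(\alpha)n}$ subsets of size at most $\alpha n$. We assume that $n$ is sufficiently large in terms of all constants; smaller instances are solved by brute force.

Graphs on the vertex set $V$ are identified with their edge sets. For a graph $H$ and $X\subseteq V$, let $e_H(X)$ be the number of edges of $H$ with both endpoints in $X$, and let $\cut_H(X)$ be the number with exactly one endpoint in $X$. A \emph{linear forest} is a union of vertex-disjoint paths. A \emph{tour} is a Hamiltonian cycle of the complete graph on $V$. For a tour $T$, the terms \emph{$T$-neighbor} and \emph{$T$-distance} refer to the cycle $T$.

We use two standard facts about independent random variables $\xi_1,\dots,\xi_k$.
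\begin{itemize}
\item \emph{(Bounded Differences~\cite{McD89})} If changing $\xi_i$ changes $f(\xi_1,\dots,\xi_k)$ by at most $a_i$, then for $t>0$ each of the events $f\ge \mathbb E f+t$ and $f\le\mathbb E f-t$ has probability at most $\exp(-2t^2/\sum_i a_i^2)$.
\item \emph{(Local Lemma~\cite{EL75,AS16})} Consider finitely many events, each determined by a subset of the variables. Suppose that each has probability at most $p$ and shares variables with at most $D$ others. If $ep(D+1)\le1$, then with positive probability none of them occurs.
\end{itemize}

\subsection{Problem}
\begin{problem}[Real TSP]
Given a set $V$ of $n$ vertices and weights $c(u,v)=c(v,u)\in\Real$ for all distinct $u,v\in V$, find a tour $T$ that minimizes $c(T)=\sum_{\{u,v\}\in T}c(u,v)$.
\end{problem}

\section{Toolkit}\label{sec:toolkit}

This section collects three known tools in the form we need. We normalize the weights (Section~\ref{sec:ft}), recall a condition for the existence of a second tour (Section~\ref{sec:lollipop}), and set up a dynamic program that serves both kinds of hints (Section~\ref{sec:dp}).

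\subsection{Frank--Tardos Theorem}\label{sec:ft}

The following theorem holds in the comparison-addition model, as verified in~\cite[Section~3.1]{FPS26a}.

\begin{theorem}[Frank--Tardos~\cite{FT87}]\label{thm:ft}
Given $\alpha\in\Real^d$, one can compute in time $d^{O(1)}$ a vector $v\in\Int^d$ with $\|v\|_\infty\le2^{O(d^3)}$ such that $\alpha^\top x$ and $v^\top x$ have the same sign for every $x\in\{-1,0,1\}^d$.
\end{theorem}

Apply the theorem to the $d=\binom n2$ edge weights. The difference of the incidence vectors of two tours lies in $\{-1,0,1\}^d$, so the order of tours is preserved. Then give the $j$-th edge the weight $2^{d+1}v_j+2^j$. This preserves all strict comparisons between tours and breaks all ties. We may therefore assume the following for the rest of the paper:
\begin{center}\itshape
The weights are integers with $n^{O(1)}$ bits, and there is a unique optimal tour, denoted by $T$.
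\end{center}

\subsection{Second Hamiltonian Cycles}\label{sec:lollipop}

The next lemma is a special case of a result of Thomassen~\cite{Tho97,Tho98}, proved by Thomason's lollipop method~\cite{Tho78}. It does not use the optimality of $T$. We include the short proof.

\begin{lemma}[Second Tour]\label{lem:lollipop}
Let $S\subseteq V$ be nonempty, with pairwise $T$-distances at least $3$. Call $u$ an \emph{end} if it has a $T$-neighbor in $S$, and denote this unique neighbor by $s(u)$. Suppose that every end $u$ is assigned a vertex $g(u)\in S\setminus\{s(u)\}$. Then there is a tour $T'\ne T$ that consists of all edges of $T-S$ and, for every end $u$, exactly one of the edges $\{u,s(u)\}$ and $\{u,g(u)\}$.
\end{lemma}
\begin{proof}
Let $G$ be obtained from $T$ by adding all edges $\{u,g(u)\}$. The graph $G-S=T-S$ consists of $|S|$ paths with at least two vertices each, and their endpoints are exactly the ends. The set $S$ is independent in $G$, and every end has exactly two $G$-neighbors in $S$. It thus suffices to find a Hamiltonian cycle $T'\neq T$ of $G$ that contains $T-S$.

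Fix an edge $\{s_0,u_0\}\in T$ with $s_0\in S$. Let $\Pi$ be the set of Hamiltonian paths of $G$ that start with $s_0,u_0$ and contain $T-S$. Each $\pi\in\Pi$ alternates between vertices of $S$ and entire paths of $T-S$. There are equally many of both, so the last vertex $u$ of $\pi$ is an end, and the last edge of $\pi$ belongs to $T-S$.

Let $s\ne s_0$ be a $G$-neighbor of $u$ in $S$, and let $w$ be the successor of $s$ on $\pi$. Adding $\{u,s\}$ to $\pi$ and deleting $\{s,w\}$ gives another path in $\Pi$, with last vertex $w$. The same operation, applied to the new path and to $s$, restores $\pi$. This defines an undirected graph on $\Pi$. In this graph, $\pi$ has degree $1$ if $u$ is adjacent to $s_0$ in $G$, and degree $2$ otherwise.

The paths of degree $1$ correspond bijectively to the Hamiltonian cycles of $G$ that contain $T-S$ and $\{s_0,u_0\}$. Their number is even by the handshake lemma. One of these cycles is $T$, so there is another.
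\end{proof}

\subsection{Rank-Based Dynamic Programming}\label{sec:dp}

For perfect matchings $M,M'$ on the same set, let $\chi(M,M')=1$ if their union, as a multigraph, is a single cycle, and let $\chi(M,M')=0$ otherwise.

\begin{theorem}[Cygan, Kratsch and Nederlof~\cite{CKN18}]\label{thm:rank}
On any set of $2k\ge2$ elements there are perfect matchings $X_a$, indexed by $a\in\{0,1\}^{k-1}$ and each computable in time $k^{O(1)}$, such that all perfect matchings $M,M'$ satisfy
\[
\chi(M,M')\equiv\sum_{a\in\{0,1\}^{k-1}}\chi(M,X_a)\,\chi(M',X_{\bar a})\pmod 2 .
\]
Here $\bar a$ is the bitwise complement of $a$.
\end{theorem}

The \emph{degree vector} of a linear forest is the vector $d\in\{0,1,2\}^V$ of its degrees. Let $n_1(d)$ be the number of entries of $d$ that equal $1$.

\begin{definition}[Capturing Family]
A family $\D\subseteq\{0,1,2\}^V$ \emph{captures} $T$ if the edges of $T$ can be ordered so that, for every $j\in[n-1]$, the degree vector of the first $j$ edges belongs to $\D$. The \emph{volume} of $\D$ is
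\[
\operatorname{vol}(\D)=\sum_{d\in\D}2^{3n_1(d)/2}.
\]
\end{definition}

The following lemma is the representative sets technique of Bodlaender, Cygan, Kratsch and Nederlof~\cite{BCKN15}, restricted to the states in $\D$.

\begin{lemma}[Restricted Dynamic Program]\label{lem:dp}
Given a polynomial-time membership test for a family $\D$, there is a deterministic algorithm that runs in time $O^*(1+\operatorname{vol}(\D))$ and outputs either a tour or nothing. If $\D$ captures $T$, then it outputs $T$.
\end{lemma}
\begin{proof}
For a nonempty linear forest $F$ with degree vector $d$, let $M_F$ be the perfect matching on $d^{-1}(1)$ that pairs the two endpoints of each path. The \emph{signature} of $F$ is the vector $(\chi(M_F,X_a))_a$ over $\mathbb F_2$. It has length $2^{n_1(d)/2-1}$.

We compute collections $\mathcal F_0,\dots,\mathcal F_{n-1}$ of linear forests, where $\mathcal F_0$ contains only the empty forest. To compute $\mathcal F_j$, extend every member of $\mathcal F_{j-1}$ by one new edge in all possible ways. Keep the results that are linear forests with degree vector in $\D$, remove duplicates, and group them by degree vector. Scan each group by nondecreasing weight, and put a forest in $\mathcal F_j$ if its signature is not in the span of the earlier signatures in that group. Finally, close each Hamiltonian path in $\mathcal F_{n-1}$ to a tour, and output the cheapest one, if any.

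\paragraph{Correctness}
Suppose that $\D$ captures $T$, and let $T_j$ consist of the first $j$ edges in the corresponding order. We show by induction that $T_j\in\mathcal F_j$ for all $j\le n-1$. If $T_{j-1}\in\mathcal F_{j-1}$, then $T_j$ is generated. Suppose that it is discarded during the scan.

The linear forest $C=T\setminus T_j$ has the same degree-one vertices as $T_j$, and $\chi(M_{T_j},M_C)=1$. By Theorem~\ref{thm:rank}, the value $\chi(M_F,M_C)$ is a linear function of the signature of $F$. Hence some earlier forest $F\ne T_j$ in the same group satisfies $\chi(M_F,M_C)=1$. The multigraph union of $F$ and $C$ is then $2$-regular and connected, so it is a tour. This tour differs from $T$ and has weight at most $c(T)$, a contradiction.

\paragraph{Running Time}
The group of a vector $d$ retains at most $2^{n_1(d)/2}$ forests. It is generated from at most $n^2$ earlier groups, whose vectors $d'$ satisfy $n_1(d')\le n_1(d)+2$. It therefore receives $O^*(2^{n_1(d)/2})$ forests. Processing one forest by incremental Gaussian elimination takes time $O^*(2^{n_1(d)})$. Sorting adds only polynomial factors, and summing over $d\in\D$ gives the bound.
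\end{proof}

\section{From the Optimal Tour to a Hint}\label{sec:structure}

In this section we prove the structural statements behind the algorithm. We fix the absolute constants
\[
\eta=10^{-8},\qquad \delta=\frac{\eta}{21},\qquad q=\frac9\eta,\qquad Q=\frac{12q}{\delta},
\]
and we set $m=\lfloor\delta n/(2Q)\rfloor$. We will construct $Q$ clusters of size $\Theta(m)$ and keep $q$ of them. Call a constant $K$ \emph{admissible} if it is an integer multiple of $1/\delta$ and $K\ge4/\delta^2$. Note that $m$ does not depend on $K$.

\begin{definition}[Hints]
For constants $\Delta,\beta>0$, a \emph{$(\Delta,\beta)$-sparse hint} is a graph $H$ on $V$ with maximum degree at most $\Delta$ and $|H\cap T|\ge\beta n$.

A \emph{cluster hint} is a sequence of $q$ pairwise disjoint sets $U_1,\dots,U_q\subseteq V$, with nonempty union $U$, such that
\begin{enumerate}[label=(\roman*)]
\item $|U_i|\le\eta|U|$ for all $i\in[q]$, and
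\item $\sum_{i=1}^q e_T(U_i)\ge(\frac12-\eta)|U|$.
\end{enumerate}
\end{definition}

\subsection{Candidate Lists}

\begin{lemma}[Balanced Lists]\label{lem:lists}
Let $K$ be admissible, let $J=K^2$, and let $A\subseteq V$ with $|A|\ge(1-\delta)n$. In deterministic polynomial time one can compute a list $N(u)\subseteq A\setminus\{u\}$ of size $J$ for every $u\in V$, such that
\begin{enumerate}[label=(\roman*)]
\item every vertex belongs to at most $(1+2\delta)J$ lists, and
\item there are prices $y\in\Real^A$ such that
\[
c(u,s')+y_{s'}\le c(u,s)+y_s
\]
for all $u\in V$, $s'\in N(u)$ and $s\in A\setminus(N(u)\cup\{u\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Introduce a variable $x_{us}\in[0,1]$ for each ordered pair with $u\in V$ and $s\in A\setminus\{u\}$. Minimize $\sum c(u,s)x_{us}$ subject to
\[
\sum_s x_{us}=J\quad(u\in V),\qquad\qquad \sum_u x_{us}\le(1+2\delta)J\quad(s\in A).
\]
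The point $x_{us}=J/|A\setminus\{u\}|$ is feasible, since $n/(|A|-1)\le1+2\delta$ for large $n$. The program is a minimum-cost flow problem with integer capacities, so an integral optimum can be found in polynomial time. Let $N(u)=\{s:x_{us}=1\}$. Then (i) holds.

By complementary slackness there are multipliers $z_u$ and $y_s$ for the two sets of constraints such that $c(u,s)+y_s-z_u$ is nonpositive when $x_{us}=1$ and nonnegative when $x_{us}=0$. This gives (ii).
\end{proof}

In the next two subsections we fix $K$, $J$, $A$ and the lists from Lemma~\ref{lem:lists}. A vertex $s\in A$ is \emph{exposed} if $s\in N(u)$ for some $T$-neighbor $u$ of $s$. If many vertices are exposed, then the lists form a sparse hint. We now study the opposite case.

\subsection{Peeling}

\begin{lemma}[Peeling Step]\label{lem:peel}
Let $B\subseteq A$ be a nonempty set without exposed vertices. Then some $s\in B$ has a $T$-neighbor $u$ with $|N(u)\cap B|<K$.
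\end{lemma}
\begin{proof}
Let $Y$ be the set of all vertices that have a $T$-neighbor in $B$. Suppose for contradiction that $|N(u)\cap B|\ge K$ for all $u\in Y$. Following~\cite{Tho98}, we first use the Local Lemma to find a set $S\subseteq B$ that has pairwise $T$-distances at least $3$ and intersects $N(u)$ for every $u\in Y$.

For each $u\in Y$, greedily choose $L(u)\subseteq N(u)\cap B$ of size $\lceil K/9\rceil$ with pairwise $T$-distances at least $5$. Mark each vertex of $V$ independently with probability $1/5$. Let $S$ consist of the marked vertices of $B$ that have no other marked vertex within $T$-distance $2$. The distance condition holds by construction.

Each $s\in L(u)$ belongs to $S$ with probability $4^4/5^5>1/13$. For fixed $u$, these events depend on disjoint sets of marks. So the bad event $L(u)\cap S=\emptyset$ has probability at most $e^{-K/117}$. The bad events of $u$ and $u'$ share a mark only if a vertex of $L(u')$ is within $T$-distance $4$ of a vertex of $L(u)$. By Lemma~\ref{lem:lists}(i), this happens for at most $9K\cdot2J=18K^3$ vertices $u'$. Since $K\ge10^4$, we have $e\cdot e^{-K/117}(18K^3+1)\le1$. Hence there is an outcome with no bad event. As $Y\ne\emptyset$, the resulting set $S$ is nonempty.

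We now apply Lemma~\ref{lem:lollipop} to $S$. Every end $u$ lies in $Y$, so we can choose $g(u)\in N(u)\cap S$. The vertex $s(u)$ is not exposed, so $s(u)\notin N(u)$, and in particular $g(u)\ne s(u)$. We obtain a tour $T'\ne T$ in which each end $u$ is joined to some $s'(u)\in\{s(u),g(u)\}$. In both $T$ and $T'$, every vertex of $S$ is joined to exactly two ends. The prices therefore cancel, and
\[
c(T')-c(T)=\sum_{\text{ends }u}\Big[\big(c(u,s'(u))+y_{s'(u)}\big)-\big(c(u,s(u))+y_{s(u)}\big)\Big].
\]
Every summand is nonpositive by Lemma~\ref{lem:lists}(ii). This contradicts the fact that $T$ is the unique optimal tour.
\end{proof}

\subsection{One Cluster}

For a set $Z\subseteq V$, which we call a \emph{fingerprint}, define
\begin{equation}\label{eq:PR}
P(Z)=\bigcup_{z\in Z}N(z),\qquad
R(Z)=\big\{u\in V:|N(u)\setminus P(Z)|\le\delta J\big\},\qquad
C(Z)=P(Z)\cup R(Z).
\end{equation}
These sets can be computed from $Z$ and the lists, without knowing $T$.

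\begin{definition}[Dense Pair]\label{def:dense}
A pair of sets $P\subseteq C\subseteq V$ is \emph{dense} if $m/3\le|P|\le2m$ and $|C|\le3m$, and at least $|C|/2-6\delta m$ edges of $T$ lie inside $C$ and have an endpoint in $P$.
\end{definition}

\begin{lemma}[Fingerprint of a Cluster]\label{lem:fingerprint}
If at most $\delta m$ vertices are exposed, then there is a set $Z\subseteq V$ with $|Z|\le n/K$ such that $(P(Z),C(Z))$ is dense.
\end{lemma}
\begin{proof}
Initialize $B$ to the set of non-exposed vertices of $A$. Repeat the following $m$ times: take $s$ and $u$ as in Lemma~\ref{lem:peel}, call $u$ the \emph{witness} of $s$, and remove $s$ from $B$. This is possible because $|A|-\delta m\ge m$.

Let $D$ be the set of the $m$ removed vertices, let $R_0$ be the set of their witnesses, and let $P_0=A\setminus B$ for the final set $B$. Then $P_0$ consists of $D$ and the exposed vertices. A vertex is the witness of at most two vertices, and $B$ only shrinks. Hence
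\[
|P_0|\le(1+\delta)m,\qquad |R_0|\ge m/2,\qquad |N(u)\setminus P_0|<K\quad\text{for all }u\in R_0 .
\]

Start with $Z=\emptyset$. As long as some $u\in R_0$ satisfies $|N(u)\setminus P(Z)|>\delta J$, add it to $Z$. Each step adds more than $\delta J-K\ge\delta J/2$ new vertices of $P_0$ to $P(Z)$. Using $J=K^2$ and $K\ge4/\delta^2$, the process ends with
\[
|Z|\le\frac{2|P_0|}{\delta J}\le\frac{4m}{\delta K^2}\le\frac{\delta m}{K}\le\frac nK .
\]
Write $P,R,C$ for the final sets in~\eqref{eq:PR}. By the stopping rule, $R_0\subseteq R$.

\paragraph{Sizes}
Since $Z\subseteq R_0$, we have $|P\setminus P_0|\le K|Z|\le\delta m$. It follows that
\begin{equation}\label{eq:PD}
|P\setminus D|\le2\delta m\qquad\text{and}\qquad|P|\le(1+2\delta)m\le2m .
\end{equation}
Counting the pairs $(u,s)\in R\times P$ with $s\in N(u)$ gives $(1-\delta)J|R|\le(1+2\delta)J|P|$, and so
\begin{equation}\label{eq:RP}
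|R|\le(1+4\delta)|P| .
\end{equation}
Together with $|R|\ge m/2$, this yields $|P|\ge m/3$. It also yields $|C|\le(2+4\delta)(1+2\delta)m\le3m$.

\paragraph{Tour Edges}
Let each $s\in P\cap D$ select the edge of $T$ that joins it to its witness. This edge lies inside $C$ and has an endpoint in $P$. An edge that is selected twice has both endpoints in $P\cap R$. Such edges are vertex-disjoint, since each vertex selects at most once. By~\eqref{eq:PD}, the number of distinct selected edges is at least
\[
|P|-2\delta m-\tfrac12|P\cap R| .
\]
On the other hand, \eqref{eq:PD} and~\eqref{eq:RP} give
\[
\tfrac12|C|=\tfrac12\big(|P|+|R|-|P\cap R|\big)\le|P|+4\delta m-\tfrac12|P\cap R| .
\]
So at least $|C|/2-6\delta m$ distinct edges are selected.
\end{proof}

\subsection{Many Clusters}

We will apply Lemma~\ref{lem:fingerprint} repeatedly, each time removing $P$ from $A$. The resulting sets $P$ are disjoint, but the sets $C$ may overlap. Passing to a subfamily makes these overlaps negligible.

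Given sets $C_1,\dots,C_Q$ and $I\subseteq[Q]$, define the pairwise disjoint sets
\begin{equation}\label{eq:U}
U_i=C_i\setminus\bigcup_{j\in I,\;j<i}C_j\qquad(i\in I).
\end{equation}

\begin{lemma}[Removing Overlaps]\label{lem:overlap}
Let $(P_1,C_1),\dots,(P_Q,C_Q)$ be dense pairs such that $P_1,\dots,P_Q$ are pairwise disjoint. Then there is a set $I\subseteq[Q]$ of size $q$ for which the sets in~\eqref{eq:U} form a cluster hint.
\end{lemma}
\begin{proof}
Let $E_i$ be the set of edges of $T$ that lie inside $C_i$ and have an endpoint in $P_i$. Since the $P_i$ are disjoint, each edge belongs to at most two sets $E_i$.

A \emph{conflict} is a triple $(i,j,e)$ with $i\ne j$ such that $e\in E_i$ has an endpoint in $C_j$. At most $2|C_j|\le6m$ edges of $T$ meet $C_j$, so there are at most $12mQ$ conflicts. A uniformly random $q$-element subset of $[Q]$ contains two given indices with probability at most $(q/Q)^2$. We can thus fix $I$ so that at most $12mq^2/Q=\delta qm$ conflicts have $i,j\in I$.

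Let $U=\bigcup_{i\in I}U_i=\bigcup_{i\in I}C_i$. This set contains $q$ disjoint sets $P_i$, so $|U|\ge qm/3$. Therefore $|U_i|\le3m\le9|U|/q=\eta|U|$. Moreover, for $i\in I$, an edge of $E_i$ lies inside $U_i$ unless it forms a conflict with some $j\in I$. Hence
\[
\sum_{i\in I}e_T(U_i)\ge\sum_{i\in I}\Big(\frac{|C_i|}2-6\delta m\Big)-\delta qm
\ge\frac{|U|}2-7\delta qm\ge\Big(\frac12-21\delta\Big)|U| .
\]
Since $21\delta=\eta$, the lemma follows.
\end{proof}

\section{From a Hint to a Faster Algorithm}\label{sec:algorithm}

We now turn each kind of hint into a capturing family of small volume (Sections~\ref{sec:sparse} and~\ref{sec:cluster}). The resulting algorithms always output a tour or nothing, and their time bounds hold even if the input is not a valid hint. In Section~\ref{sec:final} we enumerate candidate hints and prove Theorem~\ref{thm:main}.

\subsection{Sparse Hints: Small Cuts}\label{sec:sparse}

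Bj\"orklund, Husfeldt, Kaski and Koivisto~\cite{BHKK12} prune the subsets of the dynamic program when the whole tour lies in a graph of bounded degree. For us, only a small and unknown part of the tour does. We therefore use a statistical test, and reorder the tour so that it passes the test.

\begin{lemma}[Using a Sparse Hint]\label{lem:sparse}
Fix constants $\Delta\ge1$ and $0<\beta\le1$. Given a graph $H$ on $V$ of maximum degree at most $\Delta$, there is a deterministic algorithm that runs in time
\[
O^*\big(2^{(1-\beta^2/(8\Delta^2))n}\big)
\]
and outputs $T$ if $H$ is a $(\Delta,\beta)$-sparse hint.
\end{lemma}
\begin{proof}
Let $k=\lceil\sqrt n\rceil$. We apply Lemma~\ref{lem:dp} to
\[
\D=\Big\{d\in\{0,1,2\}^V:\ n_1(d)\le k+1,\quad \cut_H\big(d^{-1}(2)\big)\le\frac{|H|}2-\frac{\beta n}4\Big\}.
\]

\paragraph{Correctness}
Suppose that $|H\cap T|\ge\beta n$. Orient $T$ and split it into $k$ edge-disjoint paths with at most $k$ edges each. Assign each vertex to the path that contains its outgoing edge. Give every path an independent uniformly random label from $[n^2]$. For $0\le t\le n^2$, let $Y_t$ be the set of vertices assigned to paths with label at most $t$.

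An edge of $H$ whose endpoints are assigned to the same path is never cut by $Y_t$, and there are at least $\beta n-k$ such edges. Every other edge is cut with probability at most $1/2$. Thus
\[
\mathbb E\cut_H(Y_t)\le\tfrac12\big(|H|-\beta n+k\big).
\]
Changing one label changes $\cut_H(Y_t)$ by at most $\Delta k$. By the bounded differences inequality, the cut exceeds its expectation by $\beta n/8$ with probability $\exp(-\Omega(\sqrt n))$. The labels are distinct with probability $1-o(1)$. By a union bound over $t$, there is a choice of distinct labels such that
\[
\cut_H(Y_t)\le\frac{|H|}2-\frac{3\beta n}8+\frac k2\qquad\text{for all }t .
\]

List the paths by increasing label, and list the edges of each path in their order along $T$. Consider a prefix of this edge order, with degree vector $d$. Only the $k$ breakpoints and the tip of the current path can have degree one. Let $t$ be the label of the last completed path, or $t=0$ if there is none. The sets $d^{-1}(2)$ and $Y_t$ can differ only in breakpoints and in inner vertices of the current path, hence in at most $2k$ vertices. Their cuts thus differ by at most $2k\Delta=o(n)$. It follows that $d\in\D$, so $\D$ captures $T$.

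\paragraph{Running Time}
For a uniformly random $X\subseteq V$ we have $\mathbb E\cut_H(X)=|H|/2$, and moving one vertex changes the cut by at most $\Delta$. By the bounded differences inequality, there are at most $2^n\exp(-\beta^2n/(8\Delta^2))$ choices for $d^{-1}(2)$. The choice of $d^{-1}(1)$ and the factor $2^{3n_1(d)/2}$ together contribute $2^{O(\sqrt n\log n)}$. Since $e>2$, we get $\operatorname{vol}(\D)\le2^{(1-\beta^2/(8\Delta^2))n}$ for large $n$.
\end{proof}

\subsection{Cluster Hints: Few Open Ends}\label{sec:cluster}

Nederlof~\cite{Ned20} also combines a randomly chosen processing order with the rank-based approach. In our setting, the tour edges inside clusters leave enough room to pay for cubic-time Gaussian elimination.

\begin{lemma}[Using a Cluster Hint]\label{lem:cluster}
Given pairwise disjoint sets $U_1,\dots,U_q\subseteq V$ with union $U$, there is a deterministic algorithm that runs in time $O^*(2^{n-|U|/100})$ and outputs $T$ if the sets form a cluster hint.
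\end{lemma}
\begin{proof}
Let $\lambda=1/1000$. We try all $1000^q=O(1)$ ways of giving each set $U_i$ a label in $[1000]$. For $0\le j\le1000$, let $W_j$ be the union of the sets with label at most $j$, and write $p_j=j/1000$. We skip the labeling unless, for all $0\le j<1000$,
\begin{equation}\label{eq:sizes}
|W_j|\le(p_j+\lambda)|U|\qquad\text{and}\qquad|W_{j+1}\setminus W_j|\le2\lambda|U| .
\end{equation}
For $0\le j<1000$, let $b_j=(p_j(1-p_j)+2\lambda)|U|$, and let $\D_j$ be the set of all $d\in\{0,1,2\}^V$ such that
\begin{enumerate}[label=(\alph*)]
\item $d(v)=0$ for all $v\in U\setminus W_{j+1}$,
\item $d(v)=1$ for at most one $v\in V\setminus U$, and
\item $\sum_{v\in W_j}(2-d(v))\le b_j$.
\end{enumerate}
We apply Lemma~\ref{lem:dp} to $\D=\bigcup_j\D_j$, and output the cheapest tour found over all labelings.

\paragraph{Correctness}
Suppose that the sets form a cluster hint. The vertices of $U$ split $T$ into $|U|$ edge-disjoint paths, which we call \emph{links}. Each link has its endpoints in $U$ and its inner vertices outside $U$. Every edge of $T$ inside a set $U_i$ is a link. Hence at most $(\frac12+\eta)|U|$ links have their endpoints in different sets $U_i$.

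Choose the labels independently and uniformly at random. Let $x_j$ be the number of links with exactly one endpoint in $W_j$. Then $\mathbb E|W_j|=p_j|U|$ and $\mathbb E|W_{j+1}\setminus W_j|=\lambda|U|$, and
\[
\mathbb E x_j\le2p_j(1-p_j)\big(\tfrac12+\eta\big)|U|\le\big(p_j(1-p_j)+\lambda\big)|U| .
\]
Changing the label of $U_i$ changes each of these $3000$ random variables by at most $2|U_i|$. Also, $\sum_i(2|U_i|)^2\le4\eta|U|^2$. So each variable exceeds its expectation by $\lambda|U|$ with probability at most $\exp(-\lambda^2/(2\eta))=e^{-50}$. Therefore some labeling satisfies~\eqref{eq:sizes} and $x_j\le b_j$ for all $0\le j<1000$. Fix this labeling.

We order the edges of $T$ in phases $j=0,\dots,999$. Phase $j$ adds all remaining links with both endpoints in $W_{j+1}$. It adds them one after another, each edge by edge from one endpoint. Conditions (a) and (b) hold throughout the phase. When the phase starts, exactly the links with both endpoints in $W_j$ are present, so the sum in (c) equals $x_j$. This sum can only decrease as edges are added. Hence all degree vectors in phase $j$ belong to $\D_j$, and $\D$ captures $T$.

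\paragraph{Running Time}
Fix a labeling that satisfies~\eqref{eq:sizes}, fix $j$, and write $p=p_j$. The volume of $\D_j$ is the product of the contributions of four disjoint sets of vertices.
\begin{itemize}
\item The set $U\setminus W_{j+1}$ contributes $1$, by (a).
\item The set $V\setminus U$ contributes $O(n2^{n-|U|})$, by (b).
\item The set $W_{j+1}\setminus W_j$ contributes at most $(2+2^{3/2})^{2\lambda|U|}\le5^{2\lambda|U|}$.
\item By (c), the set $W_j$ contributes at most
\[
\sum_{d\in\{0,1,2\}^{W_j}}2^{3n_1(d)/2}\cdot6^{\,b_j-\sum_v(2-d(v))}
=6^{b_j}\Big(1+\frac{2^{3/2}}6+\frac1{36}\Big)^{|W_j|}
\le6^{b_j}\Big(\frac32\Big)^{|W_j|}.
\]
\end{itemize}
Thus $\operatorname{vol}(\D_j)=O(n2^{n-|U|+\rho|U|})$, where
\[
\rho=p\log\tfrac32+p(1-p)\log6+\lambda\big(\log\tfrac32+2\log6+2\log5\big).
\]
The last term is less than $0.011$. The first two terms equal $p\log9-p^2\log6$, which for every $p$ is at most
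\[
\frac{(\log9)^2}{4\log6}=\frac{(\log3)^2}{\log6}<0.972 .
\]
So $\rho<0.99$, and $\operatorname{vol}(\D)=O^*(2^{n-|U|/100})$.
\end{proof}

\subsection{Guessing the Hint}\label{sec:final}

It remains to choose the list lengths. Longer lists make fingerprints cheaper to guess, but they also reduce the savings from a sparse hint. A sparse hint found in round $i$ only has to pay for the fingerprints of \emph{earlier} rounds. We therefore use very long lists in the first round and shorten them in each later round.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Normalize the weights as in Section~\ref{sec:ft}. Let
\[
\beta=\frac{\delta^2}{5Q}\qquad\text{and}\qquad\gamma_{Q+1}=\frac{q\delta}{1000Q}.
\]
For large $n$ we have $\delta m/2\ge\beta n$ and $qm/300\ge\gamma_{Q+1}n$. For $i=Q,Q-1,\dots,1$, in this order, choose an admissible $K_i$ such that
\begin{equation}\label{eq:K}
h(1/K_i)\le\frac{\min\{\gamma_{i+1},\dots,\gamma_{Q+1}\}}{2Q},
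\qquad\text{and then set}\qquad
\gamma_i=\frac{\beta^2}{72K_i^4}.
\end{equation}
This is possible because $h(\alpha)\to0$ as $\alpha\to0$. All these numbers are absolute constants.

The algorithm is recursive and starts in round $1$. A call in round $i$ receives pairs $(P_j,C_j)$ for $j<i$, where $P_j\subseteq C_j$ and the sets $P_j$ are pairwise disjoint, with sizes between $m/3$ and $2m$. For $i\le Q$, the call does the following.
\begin{enumerate}
\item Let $A=V\setminus\bigcup_{j<i}P_j$. Then $|A|\ge n-2mQ\ge(1-\delta)n$. Compute the lists of Lemma~\ref{lem:lists} for $A$ and $K_i$.
\item Let $H$ be the graph of all edges $\{u,s\}$ with $s\in N(u)$. Its maximum degree is at most $3K_i^2$. Run Lemma~\ref{lem:sparse} on $H$ with parameters $\Delta=3K_i^2$ and $\beta$.
\item Enumerate all $Z\subseteq V$ with $|Z|\le n/K_i$. Whenever $m/3\le|P(Z)|\le2m$, set $(P_i,C_i)=(P(Z),C(Z))$ and make a call in round $i+1$. Since $P_i\subseteq A$, the sets $P_j$ remain disjoint.
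\end{enumerate}
A call in round $Q+1$ enumerates the constantly many $q$-element sets $I\subseteq[Q]$, and runs Lemma~\ref{lem:cluster} on the sets in~\eqref{eq:U}. At the end we return the cheapest tour found in any call.

\paragraph{Correctness}
We follow one branch of the recursion on which all pairs are dense. Consider its call in round $i\le Q$. Suppose first that more than $\delta m$ vertices are exposed with respect to the lists of this call. Every exposed vertex is incident to an edge of $H\cap T$, so $|H\cap T|\ge\delta m/2\ge\beta n$. Then $H$ is a sparse hint, and step~2 finds $T$.

Otherwise, Lemma~\ref{lem:fingerprint} shows that some fingerprint in step~3 gives a dense pair, and we follow the corresponding call. If the branch reaches round $Q+1$, then by Lemma~\ref{lem:overlap} some choice of $I$ gives a cluster hint, and Lemma~\ref{lem:cluster} finds $T$. All other calls can only output tours, so the algorithm returns $T$.

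\paragraph{Running Time}
By~\eqref{eq:K}, the number of calls in round $i\le Q+1$ is at most
\[
\prod_{j<i}2^{h(1/K_j)n}\le2^{\gamma_in/2}.
\]
The same bound applies to the total number of fingerprints enumerated in round $i-1$, and each of them is processed in polynomial time.

For $i\le Q$, step~2 takes time $O^*(2^{(1-\gamma_i)n})$ by Lemma~\ref{lem:sparse}. In round $Q+1$, the union $U$ always contains $q$ disjoint sets $P_j$, so $|U|\ge qm/3$. By Lemma~\ref{lem:cluster}, such a call takes time $O^*(2^{(1-\gamma_{Q+1})n})$. The total running time is therefore
\[
O^*\bigg(\sum_{i=1}^{Q+1}2^{\gamma_in/2}\cdot2^{(1-\gamma_i)n}\bigg)=O^*\big(2^{(1-\gamma/2)n}\big),
\qquad\text{where }\gamma=\min_i\gamma_i>0 .
\]
This is $O((2-\epsilon)^n)$ for $\epsilon=2-2^{1-\gamma/3}$. Randomness was used only to prove that certain sets and orders exist, so the algorithm is deterministic.
\end{proof}

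\begin{thebibliography}{BHKK12}

\bibitem[AS16]{AS16}
N.~Alon and J.~H. Spencer.
\emph{The Probabilistic Method}. Wiley, 4th edition, 2016.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem[BCKN15]{BCKN15}
H.~L. Bodlaender, M.~Cygan, S.~Kratsch, and J.~Nederlof.
Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth.
\emph{Inf. Comput.}, 243:86--111, 2015.

\bibitem[Bel62]{Bel62}
R.~Bellman.
Dynamic programming treatment of the travelling salesman problem.
\emph{J. ACM}, 9(1):61--63, 1962.

\bibitem[BHKK12]{BHKK12}
A.~Bj\"orklund, T.~Husfeldt, P.~Kaski, and M.~Koivisto.
The traveling salesman problem in bounded degree graphs.
\emph{ACM Trans. Algorithms}, 8(2), 2012.

\bibitem[Bj\"o14]{Bjo14}
A.~Bj\"orklund.
Determinant sums for undirected Hamiltonicity.
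\emph{SIAM J. Comput.}, 43(1):280--299, 2014. Announced at FOCS 2010.

\bibitem[CIMY26]{CIMY26}
T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu.
3SUM made simpler (without matrix multiplication), $k$-SUM hypothesis refuted for odd $k$, and real 3SUM/APSP derandomized.
arXiv:2610.42012, 2026.

\bibitem[CKN18]{CKN18}
M.~Cygan, S.~Kratsch, and J.~Nederlof.
Fast Hamiltonicity checking via bases of perfect matchings.
\emph{J. ACM}, 65(3), 2018.

\bibitem[CP15]{CP15}
M.~Cygan and M.~Pilipczuk.
Faster exponential-time algorithms in graphs of bounded average degree.
\emph{Inf. Comput.}, 243:75--85, 2015.

\bibitem[EL75]{EL75}
P.~Erd\H{o}s and L.~Lov\'asz.
Problems and results on 3-chromatic hypergraphs and some related questions.
In \emph{Infinite and Finite Sets}, pages 609--627. North-Holland, 1975.

\bibitem[FPS26a]{FPS26a}
N.~Fischer, A.~Polak, and J.~Schmidt.
3SUM is really hard: A real-to-integer reduction.
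arXiv:2610.10153, 2026.

\bibitem[FPS26b]{FPS26b}
N.~Fischer, A.~Polak, and J.~Schmidt.
Real-to-integer reduction for all-pairs shortest paths.
arXiv:2611.04847, 2026.

\bibitem[FT87]{FT87}
A.~Frank and \'E.~Tardos.
An application of simultaneous Diophantine approximation in combinatorial optimization.
\emph{Combinatorica}, 7(1):49--65, 1987.

\bibitem[HK62]{HK62}
M.~Held and R.~M. Karp.
A dynamic programming approach to sequencing problems.
\emph{J. Soc. Indust. Appl. Math.}, 10(1):196--210, 1962.

\bibitem[HK70]{HK70}
M.~Held and R.~M. Karp.
The traveling-salesman problem and minimum spanning trees.
\emph{Oper. Res.}, 18(6):1138--1162, 1970.

\bibitem[KW82]{KW82}
D.~J. Kleitman and K.~J. Winston.
On the number of graphs without 4-cycles.
\emph{Discrete Math.}, 41(2):167--172, 1982.

\bibitem[McD89]{McD89}
C.~McDiarmid.
On the method of bounded differences.
In \emph{Surveys in Combinatorics}, pages 148--188. Cambridge University Press, 1989.

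\bibitem[Ned20]{Ned20}
J.~Nederlof.
Bipartite TSP in $O(1.9999^n)$ time, assuming quadratic time matrix multiplication.
In \emph{STOC 2020}, pages 40--53, 2020.

\bibitem[Sam15]{Sam15}
W.~Samotij.
Counting independent sets in graphs.
\emph{European J. Combin.}, 48:5--18, 2015.

\bibitem[Tho78]{Tho78}
A.~G. Thomason.
Hamiltonian cycles and uniquely edge colourable graphs.
\emph{Ann. Discrete Math.}, 3:259--268, 1978.

\bibitem[Tho97]{Tho97}
C.~Thomassen.
Chords of longest cycles in cubic graphs.
\emph{J. Combin. Theory Ser. B}, 71(2):211--214, 1997.

\bibitem[Tho98]{Tho98}
C.~Thomassen.
Independent dominating sets and a second Hamiltonian cycle in regular graphs.
\emph{J. Combin. Theory Ser. B}, 72(1):104--109, 1998.

\bibitem[Woe03]{Woe03}
G.~J. Woeginger.
Exact algorithms for NP-hard problems: A survey.
In \emph{Combinatorial Optimization: Eureka, You Shrink!}, LNCS 2570, pages 185--207. Springer, 2003.

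\end{thebibliography}

\end{document}
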